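\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cov}{\operatorname{cov}}

\title{Critical points of Ising and random-cluster models\\ under covering maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini and Schramm showed that the percolation threshold cannot increase on passing to a covering graph, and Martineau and Severo showed that, under mild conditions, it strictly decreases. We prove both statements for the Ising model and for the wired random-cluster model with $1<q\leq2$, and we show that both fail for every $q>2$. The positive results follow from a comparison of magnetisations, obtained from a maximum principle for the Polchinski equation restricted to periodic external fields. The comparison also holds for continuous spins in the GHS class.
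\end{abstract}

\section{Covering inequality for random-cluster models with $q\leq 2$}

Our aim is to decide for which cluster weights $q>1$ the critical point of the random-cluster model satisfies
\begin{equation}\label{eq:goal}
\beta_c(G)\leq\beta_c(H)\qquad\text{whenever the graph $G$ covers the graph $H$,}
\end{equation}
and when the inequality is strict. Graphs are connected and locally finite. We consider maps $\pi:G\to H$ between their vertex sets such that:
\begin{itemize}
\item[(C1)] adjacent vertices have equal or adjacent images;
\item[(C2)] for each $i\in G$ and each neighbour $y$ of $\pi(i)$, some neighbour of $i$ is mapped to $y$.
\end{itemize}
For strictness we also require an integer $r$ such that:
\begin{itemize}
\item[(C3)] for each $i\in G$ there is $i'\neq i$, with $\pi(i')=\pi(i)$ and $d_G(i,i')\leq r$, such that every path starting at $i$ has the same projection as some path starting at $i'$ with a different endpoint.
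\end{itemize}

We use the following form of the model. Let $\Lambda$ be finite, let $J_{xy}=J_{yx}\geq0$ with $J_{xx}=0$, and let $h\in[0,\infty)^\Lambda$. A configuration consists of a set $\omega$ of open edges and a colouring $n\in\{0,1\}^\Lambda$ that is constant on the clusters of $\omega$. Its probability is
\begin{equation}\label{eq:model}
\P(\omega,n)\propto (q-1)^{k_0(\omega,n)}\,e^{\sum_xh_xn_x}\prod_{e\in\omega}(e^{J_e}-1),
\end{equation}
where $k_0$ counts the clusters of colour $0$. The magnetisation is $\rho_x=\E[n_x]$. For integer $q$, $n_x$ is the indicator that a Potts spin takes a given value. For $q=2$, $\sigma=2n-1$ is the Ising model with couplings $J/2$ and field $h/2$.

The wired model on a finite set $\Lambda\subset G$ has $J=\beta$ on the edges of $G$, and $h_x$ equal to $\beta$ times the number of neighbours of $x$ outside $\Lambda$. In this model $(q\rho_x-1)/(q-1)$ is the probability that $x$ is connected to the boundary. It decreases to a limit $\theta^G_x(\beta)$ as $\Lambda\uparrow G$, and $\beta_c(G)=\inf\{\beta:\theta^G_x(\beta)>0\}$ does not depend on $x$.

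\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $1<q\leq2$ and let $\pi$ satisfy (C1)--(C2). Then $\theta^G_i(\beta)\geq\theta^H_{\pi(i)}(\beta)$ for all $i$ and $\beta$. In particular \eqref{eq:goal} holds.
\item[(ii)] Assume in addition (C3), and that $G$ has degrees at most $\Delta$. There is $\delta=\delta(q,\beta,\Delta,r)>0$, locally uniform in $\beta>0$, such that $\theta^G_i(\beta-\delta)\geq\theta^H_{\pi(i)}(\beta)$. In particular, $\beta_c(G)<\beta_c(H)$ whenever $\beta_c(G)<\infty$.
\item[(iii)] For every $q>2$ there are quasi-transitive graphs $G,H$ and a covering map $\pi:G\to H$ satisfying (C1)--(C3) for which $\beta_c(G)>\beta_c(H)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Conditions (C1)--(C2) hold for covering maps (local bijections) and for quotients by free actions of groups of automorphisms. In both cases (C3) holds as soon as every vertex is within distance $r$ of another vertex of its fibre: use unique path lifting, or translate the path. Thus (ii) applies to the Cayley graphs of a finitely generated group and of any proper quotient, with corresponding generators. For example, the critical temperature of the Ising model on $\Z^2\times(\Z/k\Z)$ increases strictly when $k$ is replaced by a proper multiple.
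\end{remark}

Part (i) is a consequence of the following comparison in finite volume.

\begin{theorem}\label{thm:finite}
Let $1<q\leq2$. Consider models $(\Lambda,J,h)$ and $(\tilde\Lambda,\tilde J,\tilde h)$ and a map $\pi:\tilde\Lambda\to\Lambda$ with
\begin{equation}\label{eq:dom}
\tilde h_i-h_{\pi(i)}\geq\sum_{y\neq\pi(i)}\Big(J_{\pi(i)y}-\sum_{j\in\pi^{-1}(y)}\tilde J_{ij}\Big)_+
\qquad\text{for all } i\in\tilde\Lambda .
\end{equation}
Then $\tilde\rho_i\geq\rho_{\pi(i)}$ for all $i\in\tilde\Lambda$.
\end{theorem}

Section~\ref{sec:cont} gives a version for continuous spins such as $\varphi^4$ and sinh-Gordon fields.

For Bernoulli percolation ($q=1$), \eqref{eq:goal} is a theorem of Benjamini and Schramm \cite{BS}; see also \cite{CR}. Strictness, asked for in \cite{BS}, was proved by Martineau and Severo \cite{MS}, on whose hypotheses (C1)--(C3) are modelled. Both proofs lift an exploration of a cluster from $H$ to $G$ and rely on independence. For $q>1$ two effects compete: the cover has more room, but it has fewer short cycles, and cycles make edges more likely to be open. Theorem~\ref{thm:main} shows that the first effect always wins precisely when $q\leq2$.

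To our knowledge, \eqref{eq:goal} was not known for general coverings for any $q>1$, the Ising model included. For that model the classical special cases are the bounds by the Bethe lattice \cite{Fisher,Krinsky} and by mean-field theory \cite{Thompson}. Ruozzi \cite{Ruozzi} compared the partition functions of finite covers, which does not order the magnetisations. Watanabe \cite{Watanabe} recently put forward a covering conjecture for the first Lee--Yang zero. It concerns imaginary fields and is not addressed here.

The method is taken from the proof of the Ding--Song--Sun inequality by Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD}. They write a difference of magnetisations as the solution $W$ of a cooperative system derived from the Polchinski equation, apply the maximum principle, and obtain the boundary values by induction, as in \cite{DSS}. We take for $W$ the difference between the magnetisations of the cover and of the base, for fields that are periodic along a fibre. The Polchinski equation of the cover does not close on such fields, since its Laplacian differentiates at each site of the fibre separately. The new observation is that the missing terms are third cumulants, so that the GHS inequality turns them into a source of the right sign. A lower bound on this source gives the strict inequality.

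\subsection{The GHS inequality for $q\leq2$}

Let $C_{xy}=\partial\rho_x/\partial h_y$ and $T_{xyz}=\partial^2\rho_x/\partial h_y\partial h_z$ be the second and third cumulants of $n$. To \emph{pin} a set $S$ means to condition on $n=1$ on $S$, that is, to send $h\to\infty$ there. We write $\rho^S$ for the resulting magnetisation. By \eqref{eq:model}, pinning $y$ is the same as deleting $y$ and adding $J_{xy}$ to every $h_x$.

The law of $\omega$ is that of a random-cluster model with a ghost vertex joined to each $x$ with coupling $h_x$. We use the following standard facts \cite[Chapter~3]{Grimmett}. Both $\rho_x$ and the law of $\omega$ are increasing in $J$ and $h$, and $\rho_x\geq1/q$. Given the other edges, $e$ is open with probability between $(e^{J_e}-1)/(e^{J_e}-1+q)$ and $1-e^{-J_e}$.

Since $e^{h_yn_y}=1+(e^{h_y}-1)n_y$, the model is a mixture of the model with $h_y=0$ (superscript $0$) and the model with $y$ pinned (superscript $+$). The second has weight
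\begin{equation}\label{eq:alpha}
\alpha=\frac{(e^{h_y}-1)\rho^0_y}{1+(e^{h_y}-1)\rho^0_y},\qquad\text{so that}\quad 1-\alpha\geq e^{-h_y}.
\end{equation}
For $q=2$, the bound $T\leq0$ in the next lemma is the GHS inequality \cite{GHS}. We prove it by the type of induction used in \cite{DSS}.

\begin{lemma}\label{lem:GHS}
Let $1<q\leq2$. Then $C\geq0$ and $T\leq0$ entrywise. Moreover, with $\alpha$ as in \eqref{eq:alpha},
\begin{equation}\label{eq:qGHS}
T_{xyz}\leq-2\alpha(1-\alpha)\,C_{xy}C_{yy}C_{yz}.
\end{equation}
\end{lemma}

\begin{proof}
We induct on $|\Lambda|$ and, for given $|\Lambda|$, on the number of sites with nonzero field. If $h=0$, then given $\omega$ the clusters independently have colour $1$ with probability $1/q$. Hence
\[
C_{xz}=\tfrac1q\big(1-\tfrac1q\big)\P(x\leftrightarrow z)\geq0,\qquad
T_{xzw}=\tfrac1q\big(1-\tfrac1q\big)\big(1-\tfrac2q\big)\P(x\leftrightarrow z\leftrightarrow w)\leq0 .
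\]
Otherwise let $y$ be any site with $h_y>0$. By induction $C^0,C^+\geq0$ and $T^0,T^+\leq0$, where the cumulants of the pinned model vanish if one of their indices is $y$. Put $d_x=\rho_x^+-\rho_x^0=C^0_{xy}/\rho_y^0\geq0$ and $D=C^+-C^0$. The cumulants of the mixture are
\begin{align}
C_{xz}&=(1-\alpha)C^0_{xz}+\alpha C^+_{xz}+\alpha(1-\alpha)d_xd_z,\label{eq:Cmix}\\
T_{xzw}&=(1-\alpha)T^0_{xzw}+\alpha T^+_{xzw}
+\alpha(1-\alpha)\big[D_{xz}d_w+D_{xw}d_z+D_{zw}d_x+(1-2\alpha)d_xd_zd_w\big].\notag
\end{align}
Thus $C\geq0$. Differentiating \eqref{eq:Cmix} in $h_y$ at $h_y=0$ gives $\rho_y^0(D_{xz}+d_xd_z)=T^0_{xzy}\leq0$. Therefore $D_{xz}\leq-d_xd_z$, and
\[
T_{xzw}\leq-2\alpha(1-\alpha)\,d_xd_zd_w\leq0 .
\]
Finally $d_x\geq\rho_x^+-\rho_x=C_{xy}/\rho_y\geq C_{xy}$, which gives \eqref{eq:qGHS}.
\end{proof}

Since $T\leq0$, the effect of pinning a site decreases when other fields are raised. Hence
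\begin{equation}\label{eq:subadd}
\rho^S_x-\rho_x\leq\sum_{w\in S}(\rho^{\{w\}}_x-\rho_x),\qquad
C_{xw}\leq\rho^{\{w\}}_x-\rho_x=\frac{C_{xw}}{\rho_w}\leq q\,C_{xw}.
\end{equation}

\subsection{Comparison via a Polchinski-type equation}

Consider two models, a map $\pi:\tilde\Lambda\to\Lambda$, a site $y\in\Lambda$ and its fibre $F=\pi^{-1}(y)$. For $g\geq0$ set $h_y=g$. For $j\in F$ let $\tilde h_j=\tilde h_j(g)\geq0$ be a smooth function that tends to infinity with $g$. All other parameters are fixed, and primes denote derivatives in $g$. Define
\[
W_i(g)=\tilde\rho_i(g)-\rho_{\pi(i)}(g),\qquad a_j=\tilde h_j' .
\]
At first reading one may take $a_j=1$.

Because $n_y^2=n_y$, the partition function satisfies $Z''=Z'$. The heat flow in $h_y$ is therefore stationary up to a translation, and the Polchinski equation reduces to the ordinary differential equations
\begin{equation}\label{eq:base}
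\rho_y'=\rho_y(1-\rho_y),\qquad \rho_x''=(1-2\rho_y)\rho_x'\quad(x\in\Lambda).
\end{equation}
Its time-dependent form appears in Section~\ref{sec:cont}.

\begin{lemma}\label{lem:eq}
For $j\in F$ and $i\in\tilde\Lambda$,
\begin{align}
W_j'-(1-\tilde\rho_j-\rho_y)W_j&=R_j,\label{eq:first}\\
W_i''-(1-2\rho_y)W_i'+2\sum_{j\in F}a_j^2\tilde C_{ij}W_j&=-S_i,\label{eq:second}
\end{align}
where, with all sums over $F$,
\begin{align}
R_j&=(a_j-1)\tilde C_{jj}+\sum_{k\neq j}a_k\tilde C_{jk},\label{eq:R}\\
-S_i&=\sum_{j}\Big[\big(a_j'+(a_j^2-a_j)(1-2\rho_y)\big)\tilde C_{ij}+a_j\sum_{k\neq j}a_k\tilde T_{ijk}\Big].\label{eq:S}
\end{align}
In particular, if $1<q\leq2$ and $a_j\equiv1$, then $R_j\geq0$ and $S_i\geq0$.
\end{lemma}

\begin{proof}
We have $\tilde C_{jj}=\tilde\rho_j(1-\tilde\rho_j)$ and $\tilde T_{ijj}=(1-2\tilde\rho_j)\tilde C_{ij}$. The chain rule gives
\[
\tilde\rho_i'=\sum_ja_j\tilde C_{ij},\qquad
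\tilde\rho_i''=\sum_j\big(a_j'+a_j^2(1-2\tilde\rho_j)\big)\tilde C_{ij}+\sum_{j\neq k}a_ja_k\tilde T_{ijk}.
\]
Subtract \eqref{eq:base} and use $1-2\tilde\rho_j=1-2\rho_y-2W_j$. The last claim follows from Lemma~\ref{lem:GHS}.
\end{proof}

\subsection{Maximum principle}

The boundary of the domain consists of $g=0$ and $g=\infty$. At the second point, $y$ and $F$ are pinned.

\begin{proposition}\label{prop:MP}
Suppose that $R_j\geq0$ and $S_i\geq0$ for all $j,i$ and $g$. If $W\geq0$ entrywise at $g=0$ and at $g=\infty$, then $W\geq0$ entrywise for all $g$.
\end{proposition}

\begin{proof}
By \eqref{eq:first} and $W_j(0)\geq0$, we have $W_j\geq0$ on $[0,\infty)$ for $j\in F$. Since $\tilde C\geq0$, \eqref{eq:second} then gives $W_i''\leq(1-2\rho_y)W_i'$ for every $i$. By \eqref{eq:base}, $\rho_y'>0$ and this inequality says that $(W_i'/\rho_y')'\leq0$. So $W_i$ is a concave function of $\rho_y$, and it attains its minimum on the boundary.
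\end{proof}

\subsection{Induction and proof of Theorem~\ref{thm:finite}}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We induct on $|\Lambda|$ and then on the number of sites of $\Lambda$ with nonzero field. If $h=0$, then $\rho_x=1/q\leq\tilde\rho_i$. Otherwise choose $y$ with $h_y>0$. Replace $h_y$ by $g$, and $\tilde h_j$ by $\tilde h_j-h_y+g$ for $j\in F$. These fields are nonnegative, and \eqref{eq:dom} holds for all $g$.

At $g=0$ there is one nonzero field fewer, so $W\geq0$. At $g=\infty$ we have $W_j=0$ on $F$. The other sites form models on $\Lambda\setminus\{y\}$ and $\tilde\Lambda\setminus F$, with fields $h_x+J_{xy}$ and $\tilde h_i+\sum_{j\in F}\tilde J_{ij}$. These again satisfy \eqref{eq:dom}, because the left-hand side has decreased by at most the term indexed by $y$. So $W\geq0$ there too. Now apply Lemma~\ref{lem:eq} and Proposition~\ref{prop:MP}, and take $g=h_y$.
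\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Consider the wired models on finite sets $\Lambda\subset H$ and $\tilde\Lambda\subset\pi^{-1}(\Lambda)$, and let $i\in\tilde\Lambda$. By (C2), over each neighbour of $\pi(i)$ there is a neighbour of $i$. This neighbour either lies in $\tilde\Lambda$ or contributes $\beta$ to $\tilde h_i$. Hence \eqref{eq:dom} holds. Let $\tilde\Lambda$ and $\Lambda$ exhaust the two graphs.
\end{proof}

Quotients may be finite, which gives the following finite-size bound. It is the averaged form of the conjectured upper bound for the critical torus plateau; see \cite{CJN,LPS} for the conjecture and for matching lower bounds.

\begin{corollary}
Let $d\geq5$. The Ising model on $(\Z/L\Z)^d$, $L\geq3$, at the critical temperature of $\Z^d$ satisfies $\sum_x\langle\sigma_0\sigma_x\rangle\leq C_dL^{d/2}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:finite}, the magnetisation of the torus in a uniform field $h>0$ is at most that of $\Z^d$. At criticality and for $d\geq5$, the latter is at most $Ch^{1/3}$ by \cite{AF}. Let $M=\sum_x\sigma_x$ and $v=\langle M^2\rangle$. Symmetry gives $\langle Me^{hM}\rangle\geq hv$, and the GHS inequality gives $\langle e^{hM}\rangle\leq e^{h^2v/2}$. Taking $h=v^{-1/2}$ yields $e^{-1/2}v^{1/2}\leq CL^dv^{-1/6}$, that is, $v\leq C_dL^{3d/2}$.
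\end{proof}

\subsection{Strict inequality}

The source terms $R$ and $S$ are strictly positive when two sites of a fibre are joined by a short unpinned path. We spend this gain on lowering the couplings. Trading a local gain against a change of parameter goes back to \cite{AG} (see \cite{BGK} for $q>1$), and the use of short paths within a fibre to \cite{MS}. Throughout this subsection $1<q\leq2$, and constants depend only on $q,\beta,\Delta,r$, locally uniformly in $\beta>0$.

Call a model \emph{regular} if it is defined on a graph with degrees at most $\Delta$, its couplings on the edges lie in $[\beta/2,\beta]$, and its fields lie in $[0,3\beta\Delta]$.

\begin{lemma}\label{lem:local}
There is a constant $K$ such that, in every regular model, for all sites $x$ and all adjacent sites $v,y$,
\[
\frac{\partial\rho_x}{\partial J_{vy}}\leq q(C_{xv}+C_{xy}),\qquad C_{xx}\geq\frac1K,\qquad C_{xv}\leq KC_{xy}.
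\]
\end{lemma}

\begin{proof}
Let $e=vy$. Conditioning on $e\in\omega$ contracts $e$, and pinning the contracted vertex can only increase $\rho_x$. Thus
\[
\frac{\partial\rho_x}{\partial J_e}=\frac{\P(e\in\omega)}{1-e^{-J_e}}\big(\E[n_x\mid e\in\omega]-\rho_x\big)\leq\rho_x^{\{v,y\}}-\rho_x,
\]
and the first bound follows from \eqref{eq:subadd}. The second holds because $\rho_x\geq1/q$ and, with probability bounded below, $x$ is isolated and has colour $0$. It implies the third when $x=y$, so let $x\neq y$.

Let $N$ be the set of neighbours of $y$, and let $\hat\rho$ denote the magnetisation when $y$ is deleted and the other fields are unchanged. Monotonicity and \eqref{eq:subadd} give
\begin{equation}\label{eq:upper}
C_{xv}\leq\rho_x^{\{v\}}-\rho_x\leq\hat\rho_x^N-\hat\rho_x\leq\sum_{w\in N}(\hat\rho_x^{\{w\}}-\hat\rho_x).
\end{equation}
Let $\mathcal S\subset N$ be the set of neighbours joined to $y$ by an open edge. Then
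\[
\E[n_x\mid\mathcal S]\leq\E[n_x\mid\mathcal S,n_y=1]=\hat\rho_x^{\mathcal S}.
\]
Pinning $y$ increases $\mathcal S$ stochastically, so $\rho_x^{\{y\}}\geq\E[\hat\rho_x^{\mathcal S}]$. Therefore
\[
qC_{xy}\geq\rho_x^{\{y\}}-\rho_x\geq\sum_{w\in N}\P(\mathcal S=\{w\})\big(\hat\rho_x^{\{w\}}-\E[n_x\mid\mathcal S=\{w\}]\big).
\]
The probabilities on the right are bounded below. Given $\mathcal S=\{w\}$, we see the model without $y$, with $h_y$ added to the field at $w$. By the mixture argument leading to \eqref{eq:alpha}, the last bracket is at least $e^{-h_y}(\hat\rho_x^{\{w\}}-\hat\rho_x)$. Comparison with \eqref{eq:upper} completes the proof.
\end{proof}

Fix finite sets $\Lambda\subset H$ and $\tilde\Lambda\subset\pi^{-1}(\Lambda)$. By (C2), $H$ also has degrees at most $\Delta$. A \emph{state} is a pair $(D,h)$, where $D\subset\Lambda$ and each $h_x/\beta$, $x\in D$, is an integer between $0$ and the number of neighbours of $x$ outside $D$. To a state we attach two models.

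The \emph{base model} on $D$ has couplings $\beta$ and field $h$. The \emph{lifted model} on $\tilde D=\tilde\Lambda\cap\pi^{-1}(D)$ has field
\begin{equation}\label{eq:liftfield}
\tilde h_i=h_{\pi(i)}+\beta\,\#\{j\sim i:\ j\notin\tilde\Lambda,\ \pi(j)\in D\}.
\end{equation}
Its couplings are $\beta-\delta$ on the set of \emph{deep} edges
\[
U(D)=\{e:\ d_H(\pi(e),H\setminus D)>r,\ \ d_G(e,G\setminus\tilde\Lambda)>2r\},
\]
and $\beta$ on the other edges of $G$ inside $\tilde D$.

\begin{proposition}\label{prop:strict}
If $\delta$ is a sufficiently small constant, then $\tilde\rho_i\geq\rho_{\pi(i)}$ for every state and every $i\in\tilde D$.
\end{proposition}

\begin{proof}
We induct on $|D|$ and then on the number of nonzero fields, the case $h=0$ being trivial. Choose $y$ with $h_y>0$, so that $h_y\in[\beta,\beta\Delta]$. Put $F=\tilde D\cap\pi^{-1}(y)$, $U=U(D)$ and $U'=U(D\setminus\{y\})\subset U$. Call $j\in F$ \emph{good} if a path in $\tilde D$ of length at most $3r$ joins it to another site $j'\in F$.

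\emph{Step 1: edges of $U\setminus U'$ are close to good sites.}
Such an edge has an endpoint $u$ with $d_H(\pi(u),y)\leq r$. By (C2), there is a path of length at most $r$ from $u$ to some $j\in\pi^{-1}(y)$. By (C3), there is a path of length at most $r$ from $u$ to $u'$, and a path with the same projection as the first from $u'$ to some $j'\neq j$. All three paths stay within distance $2r$ of $u$, and their projections stay within distance $r$ of $\pi(u)$. Since the edge is deep, they lie in $\tilde D$. Hence $j$ is good, and it is joined in $\tilde D$ to both endpoints of the edge by paths of length at most $r+1$.

\emph{Step 2: trading couplings for fields.}
In a regular model on $\tilde D$, Step 1 and Lemma~\ref{lem:local} give a constant $K_1$ such that
\[
\sum_{e\in U\setminus U'}\frac{\partial\tilde\rho_i}{\partial\tilde J_e}\leq K_1\sum_{j\text{ good}}\tilde C_{ij}.
\]
Here we used that each $j$ serves a bounded number of edges. Assume that $\delta\leq\beta/2$ and $K_1\delta\leq\beta/4$. For $s\in[0,1]$, raise the couplings on $U\setminus U'$ by $s\delta$ and lower the fields at the good sites by $sK_1\delta$. These models are regular, so $\tilde\rho_i$ is nonincreasing in $s$. It therefore suffices to prove the claim for $s=1$.

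\emph{Step 3: the maximum principle.}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[1,\Delta]$ and is supported in $[1/2,2\Delta]$. Let $\eta(g)=K_1\delta\,\chi(g/\beta)$. In the base model replace $h_y$ by $g$. On $\tilde D$ take couplings $\beta-\delta$ on $U'$ and $\beta$ elsewhere, and for $j\in F$ set
\[
\tilde h_j(g)=\tilde h_j-h_y+g-\eta(g)\mathbf 1_{j\text{ good}} .
\]
At $g=h_y$ this is the model with $s=1$ from Step 2.

At $g=0$, it is the lifted model of the state with $h_y=0$, except that some couplings are larger. So $W\geq0$ by induction. At $g=\infty$, the base model is that of the state $(D\setminus\{y\},\,h+\beta\mathbf 1_{\{\cdot\sim y\}})$. The edges touching $F$ are not in $U'$, so they have coupling $\beta$. By (C2), pinning $F$ then produces fields at least as large as those that \eqref{eq:liftfield} prescribes for this state. So again $W\geq0$ by induction.

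It remains to check that $R,S\geq0$. Take $\delta$ so small that $|\eta'|\leq1/2$, and hence $a_j\in[1/2,3/2]$. If $j$ is not good, or if $g\notin[\beta/2,2\beta\Delta]$, then $a_j=1$ and $a_j'=0$. By Lemma~\ref{lem:GHS}, $R_j\geq0$ and the $j$-th term of \eqref{eq:S} is nonpositive. In the remaining case the model is regular and $\tilde h_j(g)\in[\beta/4,3\beta\Delta]$. Lemma~\ref{lem:local} and \eqref{eq:qGHS} then give a constant $c>0$ such that
\[
\tilde C_{jj'}\geq c,\qquad \tilde T_{ijj'}\leq-c\,\tilde C_{ij}.
\]
Thus $R_j\geq c/2-|\eta'|$, and the $j$-th term of \eqref{eq:S} is at most $(|\eta''|+2|\eta'|-c/4)\tilde C_{ij}$. Both have the required sign for small $\delta$, because $c$ and $K_1$ do not depend on $\delta$. Proposition~\ref{prop:MP} gives $W(h_y)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $B\subset G$ be a finite set containing $i$. Apply Proposition~\ref{prop:strict} to the state whose base model is the wired model on $\Lambda$. Choose $\Lambda$ and $\tilde\Lambda$ so large that all edges touching $B$ are deep. The field \eqref{eq:liftfield} then vanishes on $B$. Pinning $\tilde\Lambda\setminus B$ increases $\tilde\rho_i$ and turns the lifted model into the wired model on $B$ at $\beta-\delta$. Letting $B\uparrow G$ gives $\theta^G_i(\beta-\delta)\geq\theta_{\pi(i)}^H(\beta)$.

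For the last claim we may assume $\beta_c(H)<\infty$. Since $H$ has bounded degree, $\beta_c(H)>0$. Let $\beta\downarrow\beta_c(H)$ and use the local uniformity of $\delta$.
\end{proof}

\subsection{Failure for $q>2$}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\psi(s)=\log\frac{1+(q-1)s}{1-s}$. The endpoints of a single edge with coupling $J$ are connected with probability $\psi^{-1}(J)$. By the series and parallel laws \cite[Chapter~3]{Grimmett}, connection probabilities multiply in series, and their images under $\psi$ add in parallel. Two parallel copies of a network with connection probability $s$ thus have connection probability
\[
f(s)=\psi^{-1}(2\psi(s))=\frac{2s+(q-2)s^2}{1+(q-1)s^2}.
\]

Orient the $(b+1)$-regular tree so that each vertex has one parent and $b$ children. To obtain $H$, replace each edge by a new vertex, joined to the parent by one path of length $k\geq2$ and to the child by two such paths. Let $G$ be the universal cover of $H$. It is the tree whose branch points alternately have degrees $b+2$ and $3$ and are joined by paths of length $k$. Both graphs are quasi-transitive. Condition (C3) holds because every vertex of $H$ is within bounded distance of a cycle of length $2k$.

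Take $\beta=1$ and let $t=\psi^{-1}(1)^k$, which is small for large $k$. In each graph, consider the probability that a branch point of high degree is connected through its descendants to a wired boundary. It is computed by iterating, from $s=1$, the increasing map $\psi^{-1}\circ\Phi$, where
\[
\Phi_H(s)=b\,\psi\big(tf(t)s\big),\qquad \Phi_G(s)=(b+1)\,\psi\big(tf(ts)\big).
\]
Hence $\theta^H>0$ if $\Phi_H(s)>\psi(s)$ for some $s\in(0,1)$, and $\theta^G=0$ if $\Phi_G(s)<\psi(s)$ for all $s\in(0,1)$.

Let $\gamma=(q-2)/2>0$ and $A=2qbt^2$. If $A$ is of order one, then, uniformly in $s\in(0,1]$,
\[
\frac{\Phi_H(s)}s=A\big(1+\gamma t+O(t^2)\big),\qquad
\frac{\Phi_G(s)}s=A\big(1+\gamma ts+O(t^2)\big).
\]
Let $\lambda=\inf_{0<s<1}\psi(s)/s>0$, and choose $s_0<1$ such that $\psi(s)/s\geq2\lambda$ for $s\geq s_0$. Choose the integer $b$ so that
\[
A=\lambda\Big(1-\gamma t\,\frac{1+s_0}2\Big)+O(t^2).
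\]
For large $k$ we then have $\inf_s\Phi_H(s)/s>\lambda$. On the other hand, $\Phi_G(s)/s<\lambda$ for $s\leq s_0$, and $\Phi_G(s)/s<2\lambda$ for all $s$. So both criteria are met. The criterion for $H$ is open in $\beta$, and therefore $\beta_c(H)<1\leq\beta_c(G)$.
\end{proof}

\subsection{Continuous spins}\label{sec:cont}

For real spins the Polchinski flow is no longer stationary, and the argument becomes parabolic as in \cite{ABBD}. Consider on $\R^\Lambda$ the measure with density proportional to
\[
\exp\Big[\frac12\sum_{x,y}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x-\sum_xV_x(\sigma_x)\Big],
\]
with $J,h\geq0$ as before. Assume that each $V_x\in C^2$ is even and that $V_x''$ is nondecreasing on $[0,\infty)$. Then the means and covariances of the spins are nonnegative, and their third cumulants are nonpositive by \cite{EMN}.

\begin{theorem}\label{thm:cont}
Assume also that $V''_x\to\infty$ at infinity. Let $\pi:\tilde\Lambda\to\Lambda$ be a map of finite sets such that, for all $i\in\tilde\Lambda$ and $y\neq\pi(i)$,
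\[
\tilde V_i=V_{\pi(i)},\qquad \tilde h_i\geq h_{\pi(i)},\qquad \sum_{j\in\pi^{-1}(y)}\tilde J_{ij}\geq J_{\pi(i)y}.
\]
Then $\tilde\E[\sigma_i]\geq\E[\sigma_{\pi(i)}]$ for all $i$.
\end{theorem}

\begin{proof}
Let $\kappa$ bound the row sums of $J$ and $\tilde J$. Replacing $V_x''$ by $\min(V_x'',N)$ and letting $N\to\infty$, we may assume that each $V_x''$ is eventually equal to a constant larger than $\kappa+1$. We induct within this class of potentials, on $|\Lambda|$ and then on the number of nonzero fields. The case $h=0$ is trivial, so let $h_y>0$ and $F=\pi^{-1}(y)$.

\emph{The equation.}
For $t\in(0,1]$ and $u\in\R^F$, replace in the lifted measure each factor $e^{h_y\sigma_j}$, $j\in F$, by
\[
t^{-1/2}\exp\Big[\frac{\sigma_j^2}2-\frac{(\sigma_j-u_j)^2}{2t}\Big].
\]
At $t=0$ this means that $\sigma_j$ is frozen at $u_j$. Write $\tilde\E_{t,u}$ for the expectation and $z_t(u)$ for the partition function. Set $\tilde M_i=\tilde\E_{t,u}[f_i]$, where
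\[
f_i=\sigma_i\quad(i\notin F),\qquad
f_j=\sigma_j-V_y'(\sigma_j)+(\tilde J\sigma)_j+\tilde h_j-h_y\quad(j\in F).
\]
Integration by parts gives $\tilde M_j=\partial_j\log z_t=(\tilde\E_{t,u}[\sigma_j]-u_j)/t$ for $j\in F$, where $\partial_j=\partial/\partial u_j$. Both $z_t$ and $z_t\tilde M_i$ solve the heat equation, so
\[
\partial_t\tilde M_i=\frac12\sum_{j\in F}\partial_j^2\tilde M_i+\sum_{j\in F}\tilde M_j\,\partial_j\tilde M_i .
\]
Define $M_x(t,u)$, $u\in\R$, in the same way for the base model. It satisfies the same equation with $F$ replaced by $\{y\}$.

Now restrict to the diagonal $u_j=u\geq0$, and let $W_i=\tilde M_i-M_{\pi(i)}$. There $c_{ij}=\partial_j\tilde M_i\geq0$ for $j\neq i$, and $\partial_j\partial_k\tilde M_i\leq0$ by the GHS inequality. The second derivative along the diagonal is therefore at most the Laplacian, and
\begin{equation}\label{eq:parabolic}
\partial_tW_i\geq\frac12\partial_u^2W_i+M_y\,\partial_uW_i+\sum_{j\in F}c_{ij}W_j .
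\end{equation}

\emph{The boundary.}
At $u=0$ and $t>0$, the base model has no field at $y$, and $V_y$ has gained the term $(1/t-1)\sigma^2/2$ in both models. So $W\geq0$ by induction. At $t=0$, the spins outside $F$ and outside $\{y\}$ form smaller models, with fields $\tilde h_i+u\sum_{j\in F}\tilde J_{ij}$ and $h_x+uJ_{xy}$. So $W_i\geq0$ for $i\notin F$, again by induction. For $j\in F$, this and the nonnegativity of the means give
\[
W_j(0,u)\geq\sum_{k\notin F}\tilde J_{jk}\tilde M_k-\sum_{x\neq y}J_{yx}M_x\geq0 .
\]

\emph{The maximum principle.}
Shifting $\sigma_j$ by $u_j$ shows that $\partial_j\tilde M_i=\tilde\E_{t,u}[\partial f_i/\partial\sigma_j]+\cov(f_i,f_j)$. Each $V_x$ is a bounded perturbation of a function with second derivative at least $\kappa+1/2$. By the Bakry--\'Emery and Holley--Stroock criteria, the measures satisfy a Poincar\'e inequality uniformly in $t$ and $u$. The $f_i$ are Lipschitz, so the $c_{ij}$ are bounded, and likewise for the base model. By dominated convergence, $\tilde M$ and $M$ are continuous up to $t=0$. Hence $W$ and $M_y$ grow at most linearly in $u$, uniformly in $t$.

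For a large constant $L$ and any $\varepsilon>0$, the functions $W_i+\varepsilon e^{Lt}(1+u^2)$ thus satisfy \eqref{eq:parabolic} strictly. They are positive at $t=0$, at $u=0$ and for large $u$. If one of them vanished at a first time, its time derivative there would be nonpositive, while the right-hand side of \eqref{eq:parabolic} would be nonnegative. This is impossible, so $W\geq0$. At $t=1$ and $u=h_y$ this is the claim.
\end{proof}

\section*{AI statement}

This paper was written by an AI system. Its proofs have not been refereed or formally verified.

\end{document}
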